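\documentclass[11pt]{amsart}

\usepackage{amssymb,enumitem,url}
\usepackage[colorlinks=false]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{sublemma}{}[theorem]

\newcommand{\ex}[1]{\ensuremath{\mathrm{EX}_{q}(#1)}}
\newcommand{\pg}[1]{\ensuremath{\mathrm{PG}(#1)}}
\newcommand{\gf}[1]{\ensuremath{\mathrm{GF}(#1)}}
\newcommand{\spn}[1]{\langle #1\rangle}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\si}{\operatorname{si}}

\begin{document}

\title[Excluding cliques and projective geometries]
{Excluding cliques and projective geometries from
matroids over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $q$ be a power of the prime $p$.
We show that a loopless \gf{q}-representable matroid with no
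\pg{s,p}-minor and no $M(K_{t})$-minor has critical exponent
$O(s+\log t)$, where the implied constant depends only on $q$.
This order of magnitude is correct.
Thus every matroid with critical exponent $k$ has a projective
geometry or a clique with critical exponent $\Omega(k)$ as a minor,
which solves the excluded-minor form of the critical problem up to
a constant factor.
The proof also shows that a simple matroid with neither of these
minors has at most $(q^{s}t)^{O(1)}$ elements per unit of rank.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Geelen and Whittle established the next result, which had been
conjectured by Kung.

\begin{theorem}[{\cite[Theorem~1.1]{GW03}}]
\label{gw}
For every prime power $q$ and integer $t\geq 3$, there is a number
$d$ such that $|E(M)|\leq d\,r(M)$ whenever $M$ is a simple
\gf{q}-representable matroid with no $M(K_{t})$-minor.
\end{theorem}

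Throughout the paper, $q$ is a power of the prime $p$, and logarithms
are to base two unless another base is shown.
Our matroid terminology is that of~\cite{Oxl11}.
Let the loopless matroid $M$ be represented in a vector space $V$ over
\gf{q}.
Its \emph{critical exponent}, $c(M;q)$, is the least $k$ for which some
linear map $V\to\gf{q}^{k}$ is non-zero on every element of $M$.
Crapo and Rota~\cite{CR70} showed that this number is independent of the
representation.
If $G$ is a graph, then $c(M(G);q)\leq k$ exactly when $G$ is
$q^{k}$-colourable.
Our two basic examples are cliques and projective geometries over the
prime field, for which
\begin{equation}
\label{examples}
c(M(K_{t});q)=\lceil \log_{q}t\rceil
\quad\text{and}\quad
c(\pg{s-1,p};q)=\lceil \log_{q}p^{s}\rceil.
\end{equation}

The excluded-minor form of the critical problem asks which minors must
be present when the critical exponent is large.
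The minor-minimal loopless matroids with critical exponent greater
than $k$ are the \emph{tangential $k$-blocks}.
Tutte~\cite{Tut66} conjectured that there are just three binary
tangential $2$-blocks, and Seymour~\cite{Sey81} reduced this to the
$4$-flow conjecture.
A complete list for general $k$ appears to be out of reach.
For instance, Whittle~\cite{Whi88} constructed tangential $k$-blocks
of every rank from $k+1$ to $q^{k}$.

One can instead seek a short list of unavoidable minors, as Hadwiger
did for graphs.
In this spirit, Brylawski conjectured that excluding $M(K_{4})$ forces
$c(M;q)\leq 2$ (see~\cite[Section~15.3]{Oxl11}), and Walton and
Welsh~\cite{WW80} conjectured that excluding $M(K_{5})$ forces
$c(M;2)\leq 3$.
Kung~\cite{Kun87} obtained the bound $8$ in the second case.
For general $t$, the matroids in Theorem~\ref{gw} can be covered by
$\lceil d\rceil$ independent sets, so their critical exponent is at most
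$\lceil d\rceil$.
Geelen~\cite{Gee11} gave a value of $d$ that is doubly exponential in
$t$.
Nelson, Norin, and Rivera Omana~\cite{NNR23} made it singly exponential,
obtaining $d=2^{t^{4}/2}$ for binary matroids.
As far as we know, the bound on the critical exponent that results
has not been substantially improved.

We show that the two families in~\eqref{examples} account for the
critical exponent of every matroid, to within a constant factor.
For integers $s\geq 1$ and $t\geq 3$, let \ex{s,t} be the class of
\gf{q}-representable matroids with no minor isomorphic to \pg{s,p} or
$M(K_{t})$.

\begin{theorem}
\label{main}
There is a constant $C=C(q)$ such that every loopless matroid $M$ in
\ex{s,t} satisfies
\[
c(M;q)\leq C(s+\log t).
\]
\end{theorem}

If $2\leq s\leq t-2$, then \ex{s,t} contains both \pg{s-1,p} and
$M(K_{t-1})$, so~\eqref{examples} shows that only the constant can be
improved.
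Larger values of $s$ give no new classes, since $M(K_{t})$ is a
restriction of \pg{t-2,p}.
In terms of unavoidable minors, the theorem reads as follows.

\begin{corollary}
\label{blocks}
There is a constant $\varepsilon=\varepsilon(q)>0$ such that every
non-empty loopless \gf{q}-representable matroid $M$ has a minor $N$ with
$c(N;q)\geq\varepsilon\,c(M;q)$, where $N$ is either:
\begin{enumerate}[label=\textup{(\roman*)}]
\item a projective geometry over \gf{p}, or
\item the cycle matroid of a complete graph.
\end{enumerate}
\end{corollary}

So every tangential $k$-block has a projective geometry of rank
$\Omega(k)$, or a clique on $2^{\Omega(k)}$ vertices, as a minor.
The two ends of the range of $s$ deserve mention.
When $s=t-2$, we learn that the largest critical exponent of a matroid
with no $M(K_{t})$-minor is of order $t$.
When $s$ is fixed, the number of colours, $q^{c(M;q)}$, is bounded by a
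polynomial in the order of the largest clique minor.
For graphs this goes back to Mader~\cite{Mad68}.
Theorem~\ref{main} extends it to every proper minor-closed class of
matroids over a prime field.

Section~\ref{geometries} treats matroids whose size is a large power of
their rank.
There we use the polynomial Freiman--Ruzsa theorem to find a projective
geometry minor.
In Section~\ref{growth} we reduce the case of arbitrary rank to that one,
and show that $d$ can be taken to be $(q^{s}t)^{O(1)}$ for the class
\ex{s,t}.
In Section~\ref{critical} we replace the bound $\lceil d\rceil$ on the
critical exponent by one that is logarithmic in $d$, and deduce
Theorem~\ref{main}.
We also find that the growth-rate and the critical exponent of a
linearly dense class approximately determine each other
(Corollary~\ref{classes}).

Our constant is much too large to decide the exact values proposed by
Brylawski and by Walton and Welsh.
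It seems likely that the term $s$ needs no constant at all.

\begin{conjecture}
There is a constant $C=C(q)$ such that every loopless matroid $M$ in
\ex{s,t} satisfies $c(M;q)\leq s+C\log t$.
\end{conjecture}

\section{Projective geometries}
\label{geometries}

It follows from work of Geelen and Kabell~\cite{GK09} that a simple
\gf{q}-representable matroid with no \pg{s,p}-minor has size polynomial
in its rank.
Geelen, Kung, and Whittle~\cite{GKW09} showed that the size is at most
quadratic, with a coefficient depending on $s$ and $q$.
For us the degree is unimportant, provided that it is independent of
$s$, but we need the coefficient to be at most exponential in $s$.

We use two results from additive combinatorics.
In this section only, $A+B$ and $A-B$ denote sets of sums and
differences.
The first result is the Balog--Szemer\'{e}di--Gowers theorem.

\begin{theorem}[{see~\cite[Section~2.5]{TV06}}]
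\label{bsg}
There is an absolute constant $c$ with the following property.
Let $A$ be a finite non-empty subset of an abelian group, and let
$\kappa\geq 2$.
If $x+y=x'+y'$ has at least $|A|^{3}/\kappa$ solutions in $A$, then
some $A'\subseteq A$ satisfies $|A'|\geq\kappa^{-c}|A|$ and
$|A'+A'|\leq\kappa^{c}|A'|$.
\end{theorem}

The second is due to Gowers, Green, Manners, and Tao.

\begin{theorem}[{\cite[Theorem~1.1]{GGMT24}}]
\label{pfr}
Let $A$ be a finite non-empty subset of an elementary abelian $p$-group,
with $|A+A|\leq\kappa|A|$.
Then $A$ is covered by $(2\kappa)^{O(p^{3})}$ cosets of a subgroup of
size at most $|A|$.
\end{theorem}

\begin{proposition}
\label{coset}
There is a constant $\beta=\beta(p)>0$ with the following property.
Let $A$ be a finite non-empty subset of an elementary abelian $p$-group,
and let $\kappa\geq 2$.
If at least $|A|^{2}/\kappa$ pairs $(x,y)\in A^{2}$ satisfy $x+y\in A$,
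then there are a subgroup $H$ and an element $v\in A$ such that
$|H|\leq|A|$ and $|A\cap(H+v)|\geq\kappa^{-\beta}|A|$.
\end{proposition}

\begin{proof}
By the Cauchy--Schwarz inequality, $x+y=x'+y'$ has at least
$|A|^{3}/\kappa^{2}$ solutions in $A$.
Apply Theorem~\ref{bsg}, cover the resulting set $A'$ as in
Theorem~\ref{pfr}, and take a coset containing as much of $A'$ as
possible.
\end{proof}

The next lemma will let us fill a dense subset of a group by making a
small number of contractions.

\begin{lemma}
\label{fill}
Let $H$ be an abelian group of size at most $2^{m}$, where $m\geq 1$.
Let $B\subseteq H$ satisfy $0\in B$ and $|B|\geq|H|/L$.
Then there is a subgroup $T$, generated by at most
$8\log L+\log m+1$ elements of $B$, such that $B+T$ is a subgroup.
\end{lemma}

\begin{proof}
We begin with $T=\{0\}$, and add generators from $B$ one at a time.
At each stage we write $D=B+T$.
Note that if $x=b+\tau$, with $b\in B$ and $\tau\in T$, then making $b$
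a generator produces a new set $D$ that contains $D\cup(D+x)$.

We first add generators for as long as some $x\in D$ satisfies
$|D\cap(D+x)|\leq 0.9|D|$.
Each such step multiplies $|D|$ by at least $1.1>2^{1/8}$, so there are
at most $8\log L$ steps.
When they end, a standard argument shows that $G=D-D$ is a subgroup.
Indeed, every $y\in G$ satisfies $|D\cap(D+y)|>0.8|D|$.
Hence $D+y$ meets $D+y'$ for any $y,y'\in G$, and so $y-y'\in G$.
Since $0\in D$, we have $D\subseteq G$.
Moreover, $\sum_{y\in G}|D\cap(D+y)|=|D|^{2}$, so $|D|>0.8|G|$.

From now on $G$ is fixed.
It contains $B$ and $T$, so $D$ remains inside $G$ when more generators
are added.
Let $Z=G\setminus D$ and $z=|Z|/|G|$.
As $\sum_{x\in G}|Z\cap(Z+x)|=|Z|^{2}$, some $x\in D$ satisfies
\[
|Z\cap(Z+x)|\leq|Z|^{2}/|D|\leq 2z^{2}|G|.
\]
Therefore one new generator replaces $2z$ by a number no larger than
$(2z)^{2}$.
Initially $2z<1/2$.
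After $\lceil\log m\rceil$ steps we have $z<2^{-m}\leq 1/|G|$, which
means that $D=G$.
\end{proof}

\begin{theorem}
\label{size}
There is a constant $a=a(q)\geq 2$ such that, for all $r,s\geq 1$,
every simple rank-$r$ \gf{q}-representable matroid with no
\pg{s,p}-minor has at most $q^{s}(2r)^{a}$ elements.
\end{theorem}

\begin{proof}
Let $M$ be such a matroid.
We may assume that $|E(M)|\geq 2r^{2}$.
Among the simple minors of $M$ with positive rank, choose $N$ to
maximise $|E(N)|/r(N)$, and let $n=|E(N)|$.
Then $n\geq|E(M)|/r\geq 2r$.
For each $e\in E(N)$, the choice of $N$ gives
\[
n-|E(\si(N/e))|\geq n/r(N)\geq n/r.
\]
The left side is $1+\sum(|\ell|-2)$, where the sum is over the lines
$\ell$ through $e$.
So at least $n/r-1\geq n/(2r)$ elements lie in a triangle with $e$.

Represent $N$ in $V=\gf{q}^{r(N)}$, and let $A$ consist of all non-zero
multiples of the representing vectors.
Thus $n\leq|A|\leq qn$.
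Each ordered pair of distinct elements in a common triangle gives a pair
$(x,y)\in A^{2}$ with $x+y\in A$.
We can therefore apply Proposition~\ref{coset} with $\kappa=2q^{2}r$.
Let $H$ and $v$ be as in its conclusion, and let $B=(A-v)\cap H$.
Then $0\in B$ and
$|B|\geq\kappa^{-\beta}|A|\geq\kappa^{-\beta}|H|$.
Lemma~\ref{fill} supplies $b_{1},\ldots,b_{j}\in B$, generating a
subgroup $T$, such that $G=B+T$ is a subgroup and
\[
j\leq 8\beta\log\kappa+\log(r\log q)+1.
\]

Let $U$ be the \gf{q}-span of $v,v+b_{1},\ldots,v+b_{j}$.
These vectors belong to $A$, so passing to $V/U$ corresponds to a
contraction of $N$.
As $U$ contains $v$ and $T$, the image $\overline{G}$ of $G$ in $V/U$
equals the image of $B+v$, which is a subset of $A$.
Hence every non-zero vector of the additive group $\overline{G}$
represents a point of this contraction.
If $s+1$ of these vectors were independent over \gf{q}, then their
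\gf{p}-span would give a \pg{s,p}-minor.
Therefore $|\overline{G}|\leq q^{s}$, and $|B|\leq|G|\leq q^{s+j+1}$.
We conclude that
\[
|E(M)|\leq r|A|\leq r\kappa^{\beta}q^{j+1}\cdot q^{s}.
\]
The factor $r\kappa^{\beta}q^{j+1}$ is at most $(2r)^{a}$ for a constant
$a$ that depends only on $q$.
\end{proof}

\section{The growth-rate of $\mathrm{EX}_{q}(s,t)$}
\label{growth}

The proofs of Theorem~\ref{gw} in~\cite{Gee11,NNR23} build flats of
increasing rank.
At each stage they pass to a minor that is minimal subject to a lower
bound on the ratio between the numbers of configurations of two
consecutive ranks.
We adopt this scheme, which is due to Geelen.
In those proofs the ratio is divided at each stage by a factor that is
exponential in the rank.
We count dimensions of vector spaces instead of configurations, and as
a result our loss is only additive.
This leads to the following bound.

\begin{theorem}
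\label{density}
There is a constant $\gamma=\gamma(q)$ such that every simple matroid
$M$ in \ex{s,t} satisfies $|E(M)|\leq(q^{s}t)^{\gamma}\,r(M)$.
\end{theorem}

For the rest of this section, $M$ is a simple \gf{q}-representable
matroid, and $\sigma(i)$ is the largest size of a simple minor of $M$
with rank at most $i$.

A non-empty flat of a simple matroid is \emph{round} if it is not the
union of two flats of smaller rank.
Every point is round.
An element $e$ is a \emph{neighbour} of the round flat $F$ if there is
a round flat $F'\ne F$ such that $e\notin F\cup F'$ and
$\cl(F\cup e)=\cl(F'\cup e)$.

\begin{proposition}
\label{round}
If $e$ is a neighbour of the round flat $F$, then $\cl(F\cup e)$ is
round.
\end{proposition}

\begin{proof}
Let $F'$ be as in the definition, and assume that $G=\cl(F\cup e)$ is the
union of two flats, $H_{1}$ and $H_{2}$, of smaller rank.
As $F$ is round, it lies in one of them.
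As it is a hyperplane of $G$, it equals one of them.
The same holds for $F'$, so $G=F\cup F'$.
But $e\notin F\cup F'$.
\end{proof}

\begin{lemma}
\label{few}
Assume that $M$ has no $M(K_{t})$-minor.
Let $F$ be a round flat of rank $t$ in a simple minor $N$ of $M$.
Then $F$ has at most $\sigma(t+\sigma(t))$ neighbours.
\end{lemma}

\begin{proof}
Let $\{e_{1},\ldots,e_{m}\}$ be a maximal set of neighbours of $F$ that
is independent in $N/F$.
All the neighbours lie in a flat of rank $t+m$, so it is enough to prove
that $m\leq\sigma(t)$.
Fix a representation of $N$.
Let $W$ be the span of $F$, and let $v_{j}$ represent $e_{j}$.

For each $j$ there is a round flat $F_{j}\ne F$ of rank $t$ inside
$\cl(F\cup e_{j})$.
It is the union of the flats $F_{j}\cap F$ and $\cl(F_{j}-F)$, and the
first of these has rank less than $t$.
So $F_{j}-F$ contains $t$ independent elements.
After scaling, they are represented by
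\[
v_{j}+w_{j,1},\ \ldots,\ v_{j}+w_{j,t},
\]
where $w_{j,1},\ldots,w_{j,t}$ are affinely independent vectors in $W$.
Let $P_{j}$ be the set of projective points given by the differences
$w_{j,b}-w_{j,a}$ with $a\ne b$.
Then $P_{j}$ represents $M(K_{t})$.

Suppose that we choose a point $x_{j}\in P_{j}$ for every $j$, say the
one given by $w_{j,b(j)}-w_{j,a(j)}$.
The vectors $v_{j}+w_{j,a(j)}$ span a complement of $W$ in
$W+\spn{v_{1},\ldots,v_{m}}$.
Contracting them projects this space onto $W$, and sends
$v_{j}+w_{j,b(j)}$ to the point $x_{j}$.
Hence $\{x_{1},\ldots,x_{m}\}$ represents a simple minor of $N$ with rank
at most $t$.

Make these choices in order, taking $x_{j}$ outside
$\{x_{1},\ldots,x_{j-1}\}$ whenever possible.
If this is ever impossible, then the minor contains $P_{j}$, so $M$ has
an $M(K_{t})$-minor.
Therefore the $m$ points are distinct, and $m\leq\sigma(t)$.
\end{proof}

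\begin{lemma}
\label{many}
Let $t\geq 1$ be an integer and let $\rho\geq 0$.
If
\[
|E(M)|>\bigl(\rho+\sigma(1)+\cdots+\sigma(t)\bigr)\,r(M),
\]
then some simple minor of $M$ has a round flat of rank $t$ with more
than $\rho$ neighbours.
\end{lemma}

\begin{proof}
Let $N$ be a simple minor of $M$, and let $X\subseteq E(N)$.
We regard the elements of $\si(N/X)$ as the rank-one flats of $N/X$.
The \emph{projection from $X$} is the map $\pi$ that takes each element
outside $\cl(X)$ to the element of $\si(N/X)$ containing it.
A composition of projections is a projection.
We write $\pi_{e}$ for the projection from $\{e\}$.

An \emph{$i$-array} on $N$ is a function $h\colon E(N)^{i}\to\mathbb{Q}$
that vanishes except on ordered bases of round flats of rank $i$.
For a rank-$i$ flat $F$, let $h^{F}$ agree with $h$ on the ordered bases
of $F$ and vanish elsewhere.
A vector space $A$ of $i$-arrays is \emph{graded} if $h\in A$ implies
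that every $h^{F}$ is in $A$.
In this case $A$ is the direct sum of the spaces
$A^{F}=\{h^{F}\colon h\in A\}$.

Let $\pi$ be the projection from $X$.
If $y$ is an $i$-tuple of distinct independent elements of $\si(N/X)$,
define
\[
(\pi h)(y)=\sum_{x\colon\pi(x)=y}h(x),
\]
where $\pi$ acts on tuples entry by entry.
Let $\pi h$ vanish on all other tuples.
This operation is linear, and it respects composition of projections.
If $r_{N/X}(F)<i$, then $\pi h^{F}=0$.
Otherwise $\pi$ restricts to an isomorphism from $N|F$ onto its image.
In that case $\pi h^{F}$ is supported on the ordered bases of
$\cl(\pi(F))$, and it is non-zero if $h^{F}$ is.
Also, $\cl(\pi(F))$ is round if $F$ is, since a cover by two flats of
smaller rank would pull back to such a cover of $F$.
It follows that $\pi h$ is an $i$-array, and that $\pi A$ is graded
whenever $A$ is.

For a graded space $A$ and an element $e$, let
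$k_{e}(A)=\dim A-\dim\pi_{e}A$, and let $L_{e}(A)$ be the kernel of
$\pi_{e}$ on $\bigoplus_{F\not\ni e}A^{F}$.
Since $\pi_{e}$ annihilates $A^{F}$ when $e\in F$, we have
\begin{equation}
\label{kernel}
k_{e}(A)=\dim L_{e}(A)+\sum_{F\ni e}\dim A^{F}.
\end{equation}

\begin{sublemma}
\label{support}
Let $A$ be a graded space of $i$-arrays, and let $h\in L_{e}(A)$.
If $G$ is a flat of rank $i+1$ containing $e$, then
$\sum_{F\subseteq G}h^{F}\in L_{e}(A)$.
If $h^{F}\ne 0$, then $e$ is a neighbour of $F$.
\end{sublemma}

\begin{proof}
Group the terms of $h=\sum_{F\not\ni e}h^{F}$ according to
$G=\cl(F\cup e)$.
Under $\pi_{e}$, different groups are sent to arrays supported on bases
of different flats.
Hence each group is sent to zero, which proves the first statement.
If $h^{F}\ne 0$, then $\pi_{e}h^{F}\ne 0$, so the group of $h^{F}$
contains another non-zero term $h^{F'}$.
The flats $F$ and $F'$ are round and avoid $e$, and the second statement
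follows.
\end{proof}

If $g$ is a function on $E(N)^{i+1}$ and $e\in E(N)$, define
$g_{e}(x)=g(x,e)$ for $x\in E(N)^{i}$.
An \emph{$i$-pair} on $N$ consists of a graded space $A$ of $i$-arrays
and a graded space $B$ of $(i+1)$-arrays such that $g_{e}\in L_{e}(A)$
for all $g\in B$ and $e\in E(N)$.
As $g$ is determined by the functions $g_{e}$, every $i$-pair satisfies
\begin{equation}
\label{inject}
\dim B\leq\sum_{e}\dim L_{e}(A)\leq\sum_{e}k_{e}(A).
\end{equation}

\begin{sublemma}
\label{push}
If $(A,B)$ is an $i$-pair and $\pi$ is a projection, then
$(\pi A,\pi B)$ is an $i$-pair.
\end{sublemma}

\begin{proof}
Let $g\in B$, and let $f$ be an element of the projected matroid.
Let $h$ be the sum of the arrays $\pi g_{e}$ over all $e$ with
$\pi(e)=f$, so that $h\in\pi A$.
For each such $e$, the projection $\pi_{f}\pi$ factors through
$\pi_{e}$.
Hence $\pi_{f}h=0$.
By the definition of $\pi g$, we have
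$(\pi g)_{f}=\sum_{F\not\ni f}h^{F}$.
This lies in $\pi A$, because $\pi A$ is graded.
The omitted terms of $h$ are annihilated by $\pi_{f}$, so
$(\pi g)_{f}\in L_{f}(\pi A)$.
\end{proof}

\begin{sublemma}
\label{extend}
Let $A$ be a graded space of $i$-arrays on a simple minor of $M$, with
$\sum_{e}k_{e}(A)>\lambda\dim A$.
Then there is an $i$-pair $(A,B)$ with
$\dim B>(\lambda-\sigma(i))\dim A$.
\end{sublemma}

\begin{proof}
Let $B$ consist of all functions $g$ such that $g_{e}\in L_{e}(A)$ for
every $e$.
If $g\in B$ and $g(x,e)\ne 0$, then by~\ref{support}, $x$ is an ordered
basis of a round flat that has $e$ as a neighbour.
Thus $g$ is an $(i+1)$-array, by Proposition~\ref{round}.
If $G$ is a flat of rank $i+1$, then $(g^{G})_{e}$ equals
$\sum_{F\subseteq G}(g_{e})^{F}$ when $e\in G$, and is zero otherwise.
So~\ref{support} also shows that $B$ is graded.
Finally,~\eqref{kernel} gives
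\[
\dim B=\sum_{e}\dim L_{e}(A)
=\sum_{e}k_{e}(A)-\sum_{F}|F|\dim A^{F},
\]
and every rank-$i$ flat $F$ satisfies $|F|\leq\sigma(i)$.
\end{proof}

For $0\leq i\leq t$, let $\lambda_{i}=\rho+\sigma(i+1)+\cdots+\sigma(t)$,
so that $\lambda_{t}=\rho$.

\begin{sublemma}
\label{ratio}
For $1\leq i\leq t$, some simple minor of $M$ carries an $i$-pair
$(A,B)$ with $\dim B>\lambda_{i}\dim A$.
\end{sublemma}

\begin{proof}
Choose a simple minor $N$ of least rank such that
$|E(N)|>\lambda_{0}\,r(N)$, and let $A$ be the space of all $1$-arrays
on $N$.
Then $N$ is non-empty, and
$k_{e}(A)=|E(N)|-|E(\si(N/e))|>\lambda_{0}$ for every element $e$.
As $\dim A=|E(N)|$, the case $i=1$ follows from~\ref{extend}.

Now assume that the statement holds for some $i<t$, and choose the
minor $N$ and the pair $(A,B)$ so that $r(N)$ is least.
Since $B\ne 0$, the matroid $N$ is non-empty.
By~\ref{push}, every element $e$ satisfies
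$\dim\pi_{e}B\leq\lambda_{i}\dim\pi_{e}A$, and therefore
$k_{e}(B)>\lambda_{i}k_{e}(A)$.
Summing, and using~\eqref{inject}, we obtain
$\sum_{e}k_{e}(B)>\lambda_{i}\dim B$.
Applying~\ref{extend} to $B$ produces the required $(i+1)$-pair.
\end{proof}

Let $(A,B)$ be the pair given by~\ref{ratio} when $i=t$.
Write $\nu(F)$ for the number of neighbours of a round flat $F$.
From~\eqref{inject} and~\ref{support} we see that
\[
\rho\sum_{F}\dim A^{F}<\dim B\leq\sum_{e}\dim L_{e}(A)
\leq\sum_{F}\nu(F)\dim A^{F},
\]
where $F$ ranges over the round flats of rank $t$.
Hence $\nu(F)>\rho$ for some $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{density}}]
Lemma~\ref{few}, and Lemma~\ref{many} with $\rho=\sigma(t+\sigma(t))$,
imply that
\[
|E(M)|\leq(t+1)\,\sigma(t+\sigma(t))\,r(M).
\]
Theorem~\ref{size} says that $\sigma(i)\leq q^{s}(2i)^{a}$ for every
$i\geq 1$.
Thus $t+\sigma(t)\leq 2q^{s}(2t)^{a}$, and
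\[
|E(M)|\leq(t+1)\,q^{s}\bigl(4q^{s}(2t)^{a}\bigr)^{a}\,r(M).
\]
As $a$ depends only on $q$, the theorem follows.
\end{proof}

\section{Critical exponents}
\label{critical}

Suppose that $|X|\leq d\,r(X)$ for every set $X$ of elements in a
represented matroid.
We want to know how large the field must be before a single linear
functional is non-zero on all the elements.
Nagy, Pach, and Tomon~\cite{NPT21} showed, in their work on the
Alon--Jaeger--Tarsi conjecture, that any prime field that is large in
terms of $d$ will do.
Their argument allows $d$ to be of order $\log p/\log\log p$.
(See also~\cite{Jaf26}.)
We need extension fields of a fixed characteristic, and their size must
be polynomial in $d$.

\begin{theorem}
\label{avoid}
Let $d\geq 1$.
Let $M$ be represented by vectors $(v_{e})$ in a finite-dimensional
space $V$ over \gf{Q}, and assume that $|X|\leq d\,r(X)$ for every
$X\subseteq E(M)$.
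If $Q\geq 2^{11}d^{2}$, then for any scalars $(c_{e})$ there is a linear
functional $\varphi$ on $V$ such that $\varphi(v_{e})\ne c_{e}$ for
every $e\in E(M)$.
\end{theorem}

We will count the functionals with Whitney's broken
circuits~\cite{Whi32}, and show that the count is non-zero by an
induction on ratios.
Both devices are familiar from the study of chromatic roots of graphs
with bounded degree~\cite{JPR24,Sok01}.
The idea of replacing a degree bound by a bound on the number of
$2$-connected subgraphs through an edge is due to Jackson and
Sokal~\cite{JS10}.
Our matroid need not satisfy any such bound, so we begin by finding a
contraction that does.

Fix $d\geq 1$, and let $\theta=1/(2d)$.
For a matroid $N$, let $I(N)$ be the sum of $\theta^{|J|}$ over all
independent sets $J$.
We say that $N$ is \emph{stable} if it is loopless and
\[
I(N/X)\geq 2^{-|X|}I(N)\quad\text{for every }X\subseteq E(N).
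\]

\begin{lemma}
\label{stable}
If $M$ is non-empty and loopless, and $|E(M)|\leq d\,r(M)$, then $M/F$ is
stable for some flat $F\ne E(M)$.
\end{lemma}

\begin{proof}
Choose a flat $F$ that minimises $2^{r(F)}I(M/F)$.
This quantity equals $2^{r(M)}$ at the flat $E(M)$.
At the empty flat it is at most $(1+\theta)^{d\,r(M)}<2^{r(M)}$.
Hence $F\ne E(M)$.
Let $N=M/F$, let $X\subseteq E(N)$, and let $F'=\cl(F\cup X)$.
Then $I(N/X)=I(M/F')$ and $r(F')\leq r(F)+|X|$, so the required
inequality follows from the choice of $F$.
\end{proof}

Let $X$ and $K$ be disjoint sets in a matroid $N$.
We say that $K$ is \emph{attached} to $X$ if every connected component of
$N|(X\cup K)$ meets $X$.
In particular, the empty set is attached to $X$.

\begin{lemma}
\label{attached}
Let $N$ be a stable representable matroid, and let $X\subseteq E(N)$.
Then
\[
\sum_{K}(\theta/4)^{|K|}\leq 2^{|X|},
\]
where the sum is over the sets $K$ that are attached to $X$.
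\end{lemma}

\begin{proof}
Fix a representation, and write $\spn{Y}$ for the span of a set $Y$ of
elements.
Call $B\subseteq E(N)-X$ an \emph{$X$-layer} if $B$ is independent in $N$
and $(N/X)|B$ has no coloop.
The empty set is an $X$-layer.

\begin{sublemma}
\label{layers}
The sum of $(\theta/2)^{|B|}$ over all $X$-layers $B$ is at most
$2^{|X|}$.
\end{sublemma}

\begin{proof}
Let $B$ be an $X$-layer, and let $J$ be independent in $N/(X\cup B)$.
Then $B\cup J$ is independent in $N$, and $J$ is the set of coloops of
$(N/X)|(B\cup J)$.
So $B\cup J$ determines both $B$ and $J$.
Therefore
\[
I(N)\geq\sum_{B}\theta^{|B|}I(N/(X\cup B))
\geq I(N)\sum_{B}\theta^{|B|}2^{-|X|-|B|}.\qedhere
\]
\end{proof}

\begin{sublemma}
\label{peel}
If $K$ is non-empty and attached to $X$, then $K$ contains a non-empty
$X$-layer $B$ such that $K-B$ is attached to $B$.
\end{sublemma}

\begin{proof}
Let $B_{0}$ be a basis of $N|K$, and let $B$ be the union of the circuits
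of $(N/X)|B_{0}$.
Then $B$ is an $X$-layer.
If a vector of $\spn{K}\cap\spn{X}$ is expressed in the basis $B_{0}$,
then every element with a non-zero coefficient belongs to $B$.
Hence
\[
\spn{K}\cap\spn{X}\subseteq\spn{B}.
\]
The left side is not zero, for otherwise $K$ would be a union of
components of $N|(X\cup K)$.
So $B$ is non-empty.

Assume that some component $L$ of $N|K$ is disjoint from $B$.
Let $u\in\spn{L}$, and suppose that $u=x+w$, where $x\in\spn{X}$ and
$w\in\spn{K-L}$.
Then $x$ lies in $\spn{K}\cap\spn{X}$, and hence in $\spn{K-L}$.
Thus $u\in\spn{L}\cap\spn{K-L}=\{0\}$.
This shows that $L$ is a component of $N|(X\cup K)$, which is impossible
because $L$ does not meet $X$.
\end{proof}

We now show by induction on $m$ that, for every $X$, the sets $K$ with
$|K|\leq m$ contribute at most $2^{|X|}$ to the sum in the lemma.
This is clear when $m=0$.
When $m>0$, we use~\ref{peel} and the inductive hypothesis to bound the
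contribution by
\[
1+\sum_{B\ne\emptyset}(\theta/4)^{|B|}\,2^{|B|},
\]
where $B$ ranges over $X$-layers.
By~\ref{layers}, this is at most $2^{|X|}$.
\end{proof}

\begin{lemma}
\label{sieve}
Let $N$ be a stable matroid, represented by vectors $(v_{e})$ in a
finite-dimensional space $V$ over \gf{Q}, where $Q\geq 2^{11}d^{2}$.
For any scalars $(c_{e})$, some linear functional $\varphi$ on $V$
satisfies $\varphi(v_{e})\ne c_{e}$ for every $e\in E(N)$.
\end{lemma}

\begin{proof}
Fix a linear order on $E=E(N)$.
For a functional $\varphi$, let
$D(\varphi)=\{e\colon\varphi(v_{e})=c_{e}\}$.
A circuit is \emph{consistent} if it lies in $D(\varphi)$ for some
$\varphi$.
By a \emph{broken circuit} we mean a consistent circuit with its least
element removed.
Let $\Delta$ be the family of independent sets that contain no broken
circuit.
It is closed under taking subsets, and it contains the empty set because
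$N$ is loopless.

Let $z=-1/Q$.
For disjoint sets $S\subseteq E$ and $X\in\Delta$, define
\[
Z(S,X)=\sum_{\substack{Y\subseteq S\\ X\cup Y\in\Delta}}z^{|Y|},
\]
and let $Z(S)=Z(S,\emptyset)$.

\begin{sublemma}
\label{count}
The number of functionals $\varphi$ with $D(\varphi)=\emptyset$ is
$|V|\,Z(E)$.
\end{sublemma}

\begin{proof}
An independent set $Y$ lies in $D(\varphi)$ for exactly $|V|\,Q^{-|Y|}$
functionals.
Hence
\[
|V|\,Z(E)=\sum_{\varphi}\
\sum_{Y\in\Delta,\ Y\subseteq D(\varphi)}(-1)^{|Y|}.
\]
The inner sum is $1$ if $D(\varphi)$ is empty.
Otherwise, let $f$ be the least element of $D(\varphi)$.
The inner sum will cancel in pairs if $Y\cup f\in\Delta$ whenever
$Y\in\Delta$ and $Y\subseteq D(\varphi)-f$.
Assume that this fails for some $Y$.
Every circuit in $D(\varphi)$ is consistent, so $Y\cup f$ contains a
broken circuit $C-g$, where $g$ is the least element of the consistent
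circuit $C$.
The linear dependence on $C$ is satisfied both by the scalars $c_{e}$ and
by the scalars $\varphi(v_{e})$.
These agree on $C-g$, so $g\in D(\varphi)$.
Thus $f\leq g$, and $C-g\subseteq Y$.
This contradicts $Y\in\Delta$.
\end{proof}

\begin{sublemma}
\label{ratios}
Let $S\subseteq E$.
Then:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $|Z(S-e)|\leq 2|Z(S)|$ for every $e\in S$, and
\item $|Z(S,X)|\leq 2^{|X|}|Z(S)|$ for every $X\in\Delta$ disjoint from
$S$.
\end{enumerate}
\end{sublemma}

\begin{proof}
Assume that both statements hold for all proper subsets of $S$.
Let $e\in S$.
If $\{e\}\notin\Delta$, then $Z(S)=Z(S-e)$.
Otherwise $Z(S)=Z(S-e)+zZ(S-e,\{e\})$, and statement~(ii) for $S-e$ gives
$|Z(S)|\geq(1-2/Q)|Z(S-e)|$.
So~(i) holds for $S$.

Now fix $X$ as in~(ii).
For each $K\in\Delta$ with $K\subseteq S$, let
\[
\mu(K)=\sum_{\substack{Y\subseteq K\\ X\cup Y\in\Delta}}(-1)^{|K-Y|}.
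\]
If $Y\in\Delta$ and $Y\subseteq S$, then by M\"{o}bius inversion,
$\sum_{K\subseteq Y}\mu(K)$ is $1$ when $X\cup Y\in\Delta$, and is $0$
otherwise.
Multiplying by $z^{|Y|}$ and summing over $Y$, we obtain
\[
Z(S,X)=\sum_{K}\mu(K)\,z^{|K|}\,Z(S-K,K).
\]
Certainly $|\mu(K)|\leq 2^{|K|}$.
We also have
\[
|Z(S-K,K)|\leq 2^{|K|}|Z(S-K)|\leq 4^{|K|}|Z(S)|.
\]
This is trivial if $K$ is empty, and otherwise it follows from~(ii) for
$S-K$ and from~(i) for $S$ and its subsets.
Since $8/Q\leq(\theta/8)^{2}$, we deduce that
\begin{equation}
\label{majorant}
|Z(S,X)|\leq|Z(S)|\sum_{K\colon\mu(K)\ne 0}(\theta/8)^{2|K|}.
\end{equation}

Assume that $\mu(K)\ne 0$, and let $y\in K$.
There is a set $Y\subseteq K-y$ such that $X\cup Y$ is in $\Delta$ and
$X\cup Y\cup y$ is not, or else the terms of $\mu(K)$ cancel in pairs.
So $X\cup Y\cup y$ contains a circuit or a broken circuit.
This set contains $y$, and it meets $X$ because $K\in\Delta$.
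Hence there is a circuit $C_{y}$ that contains $y$, meets $X$, and has at
most one element outside $X\cup K$.
Let
\[
K^{+}=\Bigl(\,\bigcup_{y\in K}C_{y}\Bigr)-X.
\]
Then $K^{+}$ is attached to $X$, it contains $K$, and
$|K^{+}|\leq 2|K|$.
A given set $L$ equals $K^{+}$ for at most $2^{|L|}$ sets $K$.
Therefore the sum in~\eqref{majorant} is at most
$\sum_{L}2^{|L|}(\theta/8)^{|L|}$, where $L$ ranges over the sets attached
to $X$.
Lemma~\ref{attached} bounds this by $2^{|X|}$, so~(ii) holds for $S$.
\end{proof}

As $Z(\emptyset)=1$, repeated use of~\ref{ratios}(i) shows that
$Z(E)\ne 0$.
The lemma now follows from~\ref{count}.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{avoid}}]
We use induction on $|E(M)|$, and may assume that $M$ is non-empty.
The hypothesis implies that $M$ is loopless.
Let $F$ be the flat given by Lemma~\ref{stable}.
By induction there is a functional $\psi$ on $V$ with
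$\psi(v_{e})\ne c_{e}$ for all $e\in F$.
Apply Lemma~\ref{sieve} to the representation of $M/F$ in $V/\spn{F}$,
using the scalars $c_{e}-\psi(v_{e})$.
We obtain a functional $\psi'$ on $V$ that vanishes on $\spn{F}$ and
satisfies $\psi'(v_{e})\ne c_{e}-\psi(v_{e})$ for all $e\notin F$.
Then $\varphi=\psi+\psi'$ is as required.
\end{proof}

\begin{corollary}
\label{logarithm}
Let $d\geq 1$.
If $M$ is \gf{q}-representable and $|X|\leq d\,r(X)$ for every
$X\subseteq E(M)$, then $c(M;q)\leq 2\log_{q}d+12$.
\end{corollary}

\begin{proof}
Let $k=\lceil\log_{q}(2^{11}d^{2})\rceil$, so that
$k\leq 2\log_{q}d+12$.
Represent $M$ in $\gf{q}^{r}$, and regard the same vectors as a
representation over \gf{q^{k}}.
Theorem~\ref{avoid}, with every $c_{e}$ equal to zero, gives a functional
that is non-zero on each element.
Its restriction to $\gf{q}^{r}$ is a \gf{q}-linear map into \gf{q^{k}},
which has dimension $k$ over \gf{q}.
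\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\textup{\ref{main}}]
Simplification does not change the critical exponent of a loopless
matroid, so we assume that $M$ is simple.
Theorem~\ref{density} applies to every restriction of $M$.
Hence we can use Corollary~\ref{logarithm} with $d=(q^{s}t)^{\gamma}$,
and
\[
c(M;q)\leq 2\gamma(s+\log_{q}t)+12\leq(2\gamma+12)(s+\log t).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{blocks}}]
Choose $s\geq 1$ and $t\geq 2$ as large as possible so that \pg{s-1,p}
and $M(K_{t})$ are isomorphic to minors of $M$.
Let $k$ be the larger of their critical exponents.
By~\eqref{examples}, both $s$ and $\log t$ are at most $k\log q$.
As $M$ belongs to \ex{s,t+1}, Theorem~\ref{main} gives
\[
c(M;q)\leq C(s+2\log t)\leq(3C\log q)\,k.\qedhere
\]
\end{proof}

Finally, Corollary~\ref{logarithm} gives the right order of magnitude
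for every minor-closed class to which it applies.

\begin{corollary}
\label{classes}
There is a constant $\delta=\delta(q)>0$ with the following property.
Let $\mathcal{M}$ be a minor-closed class of \gf{q}-representable
matroids that contains $M(K_{2})$ but does not contain every graphic
matroid.
Let $d$ be the supremum of $|E(M)|/r(M)$ over its non-empty simple
members, and let $k$ be the largest critical exponent of a loopless
member.
Then
\[
\delta\log d\leq k\leq 2\log_{q}d+12.
\]
\end{corollary}

\begin{proof}
Theorem~\ref{gw} shows that $d$ is finite, and the upper bound is
Corollary~\ref{logarithm}.
Choose $s$ and $t$ as large as possible so that $\mathcal{M}$ contains
\pg{s-1,p} and $M(K_{t})$.
Again $s$ and $\log t$ are at most $k\log q$.
Since $\mathcal{M}\subseteq\ex{s,t+1}$, Theorem~\ref{density} implies
that
\[
\log d\leq\gamma(s\log q+2\log t)\leq\gamma(\log q+2)(\log q)\,k.\qedhere
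\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{CR70}
H.~H. Crapo and G.-C. Rota.
\emph{On the foundations of combinatorial theory: Combinatorial
geometries}. MIT Press, Cambridge, Mass. (1970).

\bibitem{Gee11}
J.~Geelen. Small cocircuits in matroids.
\emph{European J. Combin.} \textbf{32} (2011), 795--801.

\bibitem{GK09}
J.~Geelen and K.~Kabell. Projective geometries in dense matroids.
\emph{J. Combin. Theory Ser. B} \textbf{99} (2009), 1--8.

\bibitem{GKW09}
J.~Geelen, J.~P.~S. Kung, and G.~Whittle.
Growth rates of minor-closed classes of matroids.
\emph{J. Combin. Theory Ser. B} \textbf{99} (2009), 420--427.

\bibitem{GW03}
J.~Geelen and G.~Whittle. Cliques in dense \gf{q}-representable matroids.
\emph{J. Combin. Theory Ser. B} \textbf{87} (2003), 264--269.

\bibitem{GGMT24}
W.~T. Gowers, B.~Green, F.~Manners, and T.~Tao.
Marton's conjecture in abelian groups with bounded torsion.
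arXiv:2404.02244.

\bibitem{JS10}
B.~Jackson and A.~D. Sokal. Maxmaxflow and counting subgraphs.
\emph{Electron. J. Combin.} \textbf{17} (2010), R99.

\bibitem{Jaf26}
A.~Jafari. A nowhere-zero point for several linear mappings
simultaneously. arXiv:2608.23647.

\bibitem{JPR24}
M.~Jenssen, V.~Patel, and G.~Regts.
Improved bounds for the zeros of the chromatic polynomial via Whitney's
Broken Circuit Theorem.
\emph{J. Combin. Theory Ser. B} \textbf{169} (2024), 233--252.

\bibitem{Kun87}
J.~P.~S. Kung.
Excluding the cycle geometries of the Kuratowski graphs from binary
geometries.
\emph{Proc. London Math. Soc. (3)} \textbf{55} (1987), 209--242.

\bibitem{Mad68}
W.~Mader. Homomorphies\"{a}tze f\"{u}r Graphen.
\emph{Math. Ann.} \textbf{178} (1968), 154--168.

\bibitem{NPT21}
J.~Nagy, P.~P. Pach, and I.~Tomon.
Additive bases, coset covers, and non-vanishing linear maps.
arXiv:2111.13658.

\bibitem{NNR23}
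P.~Nelson, S.~Norin, and F.~Rivera Omana.
On the density of matroids omitting a complete-graphic minor.
arXiv:2306.15061.

\bibitem{Oxl11}
J.~Oxley. \emph{Matroid theory}, second edition.
Oxford University Press, Oxford (2011).

\bibitem{Sey81}
P.~D. Seymour. On Tutte's extension of the four-colour problem.
\emph{J. Combin. Theory Ser. B} \textbf{31} (1981), 82--94.

\bibitem{Sok01}
A.~D. Sokal.
Bounds on the complex zeros of (di)chromatic polynomials and Potts-model
partition functions.
\emph{Combin. Probab. Comput.} \textbf{10} (2001), 21--77.

\bibitem{TV06}
T.~Tao and V.~Vu. \emph{Additive combinatorics}.
Cambridge University Press, Cambridge (2006).

\bibitem{Tut66}
W.~T. Tutte. On the algebraic theory of graph colorings.
\emph{J. Combin. Theory} \textbf{1} (1966), 15--50.

\bibitem{WW80}
P.~N. Walton and D.~J.~A. Welsh.
On the chromatic number of binary matroids.
\emph{Mathematika} \textbf{27} (1980), 1--9.

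\bibitem{Whi32}
H.~Whitney. A logical expansion in mathematics.
\emph{Bull. Amer. Math. Soc.} \textbf{38} (1932), 572--579.

\bibitem{Whi88}
G.~Whittle. Quotients of tangential $k$-blocks.
\emph{Proc. Amer. Math. Soc.} \textbf{102} (1988), 1088--1098.

\end{thebibliography}

\end{document}
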